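# Optimal Łojasiewicz exponents for maps between 2-spheres and the asymptotics of harmonic map flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Łojasiewicz inequality for all maps $S^2\to S^2$ of bounded energy, with no hypothesis on their bubbling, and determine the optimal exponent at every energy level. It follows that every harmonic map flow $S^2\to S^2$ converges as $t\to\infty$, with unique bubble points. The same estimates apply at finite-time singularities of flows from any surface into $S^2$. There, for every $\gamma<1$, the limit map is $C^\gamma$ and all bubbling occurs within distance $(T-t)^\gamma$ of the singular point.

## 1. Introduction

For a map $u$ from a surface to the unit sphere $S^2\subset\mathbb R^3$, put
$$e(u)=\tfrac12|\nabla u|^2,\qquad E(u)=\int e(u),\qquad \tau(u)=\Delta u+|\nabla u|^2u .$$
Harmonic map flow is $\partial_tu=\tau(u)$. For $u:S^2\to S^2$ the *energy defect* is
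$$\mathcal D(u)=E(u)-4\pi|\deg u|.$$
Harmonic maps $S^2\to S^2$ are holomorphic or antiholomorphic, so they have defect zero. An almost harmonic map can contain bubbles of both orientations. Its defect is then close to $8\pi k$, where $k$ is the total degree of the bubbles of the minority orientation.

The problem we solve is whether
$$\operatorname{dist}(E(u),4\pi\mathbb Z)\le C\|\tau(u)\|_{L^2}^a\tag{1}$$
holds with some $a>1$ under an energy bound alone, and if so for which $a$. An exponent $a>1$ is what forces the flow to converge.

### Previous results

**The inequality and infinite time.** Topping proved (1) with $a=2$ for maps of small defect [T1]. In [T2] he extended it to certain mixed bubble trees: opposite orientations must not bubble at the same point, and the body map must have nonzero energy density where bubbles of the opposite orientation attach. Without such hypotheses $a=2$ fails [T3].

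The best general result is due to Waldron [W1]. He proved (1) with $a=1$ for all maps, and with some $a>1$ when the body map is nonconstant. He deduced convergence of flows that have a nonconstant subsequential weak limit. This leaves open the case of a constant body map with bubbles of both orientations.

**Finite time.** For target $S^2$, Waldron [W2] proved that the map $u(T)$ at a singular time is continuous, with a modulus of continuity given by negative powers of $|\log r|$. He notes that his argument does not give Hölder continuity without the endpoint Łojasiewicz exponent. Rupflin, Waldron and Woodward [RWW] proved continuity for analytic targets when only one bubble forms at the point.

Hölder continuity and the bound $O(T-t)$ on the bubbling scale are known for *almost holomorphic* flows, by Song and Waldron [SW]. He, Li and Song [HLS] refined these results. Their hypotheses exclude bubbles of opposite orientations.

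### New results

**Theorem 1.** *Let $k\ge1$ and $m\in\mathbb Z$. There is $C=C(k,m)$ such that every smooth $u:S^2\to S^2$ of degree $m$ with $|\mathcal D(u)-8\pi k|\le4\pi$ satisfies*
$$|\mathcal D(u)-8\pi k|\le C\,\delta^{\frac{2k}{2k-1}}\,(1+|\log\delta|)^4,\qquad \delta=\|\tau(u)\|_{L^2}.$$
*For every $k$ and $m$, the exponent $\frac{2k}{2k-1}$ cannot be increased. For $k=1$ the logarithmic factor cannot be removed.*

Together with Topping's case $k=0$, this covers all maps.

**Theorem 2.** *Let $u$ be Struwe's solution of harmonic map flow from $S^2$, with any smooth metric, to the round $S^2$, with arbitrary initial map in $W^{1,2}$. Then $\mathcal D(u(t))\to8\pi k$ for an integer $k\ge0$. There are a harmonic map $u_\infty$, finitely many points $x_j$ and positive integers $n_j$ such that, as $t\to\infty$:*

- *$u(t)\to u_\infty$ in $L^2$, and smoothly on compact subsets of $S^2\setminus\{x_j\}$;*
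- *$e(u(t))\,dA\rightharpoonup e(u_\infty)\,dA+4\pi\sum_j n_j\,\mathrm{Dirac}_{x_j}$.*

*Moreover,*
$$\|u(t)-u_\infty\|_{L^2}\le\begin{cases}Ce^{-ct},&k=0,\\ Ce^{-ct^{1/5}},&k=1,\\ C_\beta\, t^{-\beta}\ \text{ for every }\beta<\frac1{2k-2},&k\ge2.\end{cases}$$
*For each $k\ge2$ there is such a flow with $u_\infty$ constant and $\|u(t)-u_\infty\|_{L^2}\ge c\,t^{-1/(2k-2)}$ for large $t$.*

**Theorem 3.** *Let $B$ be a disc about a point $x_0$ of any Riemannian surface. Let $u$ be a harmonic map flow into $S^2$ with bounded energy, smooth on $(\overline B\times[0,T])\setminus\{(x_0,T)\}$. For every $\gamma\in(0,1)$ there is $C$ such that, for small $R$ and $T-t$,*
$$\int_{B_R(x_0)}\operatorname{dist}(x,x_0)^2\,|\nabla u(t)|^2\le C\,(R^2+T-t)^{1+\gamma}.\tag{2}$$
*Consequently $u(T)\in C^\gamma(B)$, and*
$$E\big(u(t);\,B_R(x_0)\setminus B_{(T-t)^\gamma}(x_0)\big)\le C\big(R^{2\gamma}+(T-t)^{1-\gamma}\big).\tag{3}$$

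Theorem 3 applies to every finite-time singularity of a Struwe solution into $S^2$. Bubbles of scale $(T-t)/|\log(T-t)|^2$ do occur [RS, DPW], so bubbling cannot be confined to radius $(T-t)^\gamma$ for any $\gamma>1$.

We do not claim the endpoint $\gamma=1$, the best power of the logarithm in Theorem 1, or uniqueness of the bubble maps themselves.

### Method

Our truncation of small scales comes from Rupflin's rigidity theorem for almost minimisers [R]. She estimates the defect through the splitting $du=\partial u+\bar\partial u$, measures each bubble in its own Möbius gauge, and uses Riesz potential estimates at their scale-invariant endpoint. This costs only a logarithm, and the logarithm stays under control because scales below a fixed power of the small parameter are never resolved. She also identifies the logarithmic capacity of necks as the source of the sharp rate.

We work above the minimal energy level, where neither $\partial u$ nor $\bar\partial u$ is small. We integrate each half of $du$ to an approximate surface of constant mean curvature, an approximate form of Bonnet's parallel surface construction. A test field built from these surfaces bounds the energy error by a bubble scale (Proposition 6). The Li–Yau inequality [LY], in the manner of Simon's monotonicity formula [S2], then gives a capacity bound that controls this scale (Proposition 8).

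The Hopf differential estimate (8) is Topping's [T2]. The Gaussian framework of Section 6 is that of [W2].

## 2. Tools

We write $\|\cdot\|_r$ for the $L^r$ norm and $|A|$ for area. We use the following known results.

**Bubbling, with energy identity and no necks** ([DT, QT, LW]; see the summary in [T2]). Let $u_i:S^2\to S^2$ be smooth, with bounded energy and $\|\tau(u_i)\|_2\to0$. After passing to a subsequence, there are finitely many nonconstant harmonic maps $\omega^j:S^2\to S^2$, Möbius maps $M_i^j$, scales $\lambda_i^j\in(0,1]$, and finite sets $P^j,Y\subset S^2$ with these properties.

- **(B1)** On compact subsets of $S^2\setminus P^j$, we have $|dM^j_i|\asymp\lambda_i^j$ and $u_i\circ M_i^j\rightharpoonup\omega^j$ in $W^{2,2}$.
- **(B2)** For compact sets $K^j\subset S^2\setminus P^j$, the sets $M_i^j(K^j)$ are pairwise disjoint for large $i$.
- **(B3)** Given $\varepsilon>0$, the $K^j$ can be chosen so that, for large $i$, outside $\bigcup_jM_i^j(K^j)$ the map $u_i$ has energy less than $\varepsilon$ and takes values within $\varepsilon$ of $Y$.

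The weak limit of $u_i$, called the body map, is harmonic. If it is nonconstant, it is counted among the $\omega^j$, with scale $1$.

**Small energy estimates** ([DT, Lemma 2.1], [SW, Theorem 3.4]). If $\Omega'\Subset\Omega$ and $E(u;\Omega)$ is small, then
$$\|\nabla u\|_{W^{1,2}(\Omega')}\le C\big(\|\nabla u\|_{L^2(\Omega)}+\|\tau(u)\|_{L^2(\Omega)}\big).\tag{4}$$
If a smooth flow has energy at most $\varepsilon\le\varepsilon_0$ on a small ball $B_r(x)$ throughout $[t-r^2,t]$, then $|\nabla^lu(x,t)|\le C_l\,r^{-l}\sqrt\varepsilon$ for $l\ge1$.

**Struwe's solution** [St] has nonincreasing energy. It is smooth for $t>0$ except at finitely many space-time points, at each of which a harmonic sphere bubbles off.

We also use Wente's $L^\infty$ estimate for Jacobians, the Hardy–Littlewood–Sobolev inequality, the bound $\|g\|_r\le C\sqrt r\,\|g\|_{W^{1,2}}$ for $r\ge2$, and
$$\int_A\operatorname{dist}(x,y)^{-1}\,dx\le C|A|^{1/2}.\tag{5}$$

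Finally, suppose $\psi$ is Lipschitz on $S^2$, with $\psi\le0$ on a set of area $a^2>0$ and $\psi\ge h>0$ on a set of area $b^2>0$. Then
$$2\pi h^2\le\log\frac{4\pi}{ab}\int|\nabla\psi|^2.\tag{6}$$
Indeed, spherical symmetrisation reduces this to two antipodal caps. The annulus between them is conformal to a cylinder of circumference $2\pi$ and length at most $\log(4\pi/ab)$.

## 3. Estimates for almost harmonic maps

Throughout this section, $u_i:S^2\to S^2$ is a sequence of smooth maps of bounded energy with
$$\|\tau(u_i)\|_2\le\delta_i,\qquad 0<\delta_i\to0.$$
We pass to a subsequence satisfying (B1)–(B3), drop the index $i$, and put $L=|\log\delta|$. All statements hold for large $i$. Constants may depend on the sequence but not on $i$.

Call $\omega^j$ *positive* if it is holomorphic and *negative* otherwise. Let $p$ and $q$ be the total absolute degrees of the positive and negative maps. Let $\lambda_+$ and $\lambda_-$ be the largest positive and negative scales, with value $0$ if there is no map of that sign. Put
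$$\lambda_*=\min(\lambda_+,\lambda_-).$$
Composing $u$ with a reflection interchanges the two signs.

### 3.1. The two surfaces

Define $\mathbb R^3$-valued one-forms and their energies by
$$\alpha^\pm=\tfrac12(du\pm u\times *du),\qquad e_\pm=\tfrac12|\alpha^\pm|^2,\qquad E_\pm=\int e_\pm .$$
In an oriented orthonormal frame, $\alpha_2^\pm=\pm u\times\alpha_1^\pm$. Thus $\alpha^\pm_1$ and $\alpha^\pm_2$ are orthogonal vectors in $u^\perp$, each of squared length $e_\pm$.

We have $e_++e_-=e(u)$ and $e_+-e_-=J$, the Jacobian of $u$. Hence $\mathcal D(u)=2\min(E_+,E_-)$. By (B1)–(B3), $E_+\to4\pi p$ and $E_-\to4\pi q$. Since $E_+-E_-\in4\pi\mathbb Z$,
$$E(u)-4\pi(p+q)=2(E_--4\pi q)=2(E_+-4\pi p).\tag{7}$$

In a stereographic coordinate $z$, the Hopf differential $\phi=u_z\cdot u_z$ satisfies
$$|\phi|=\tfrac12|\alpha^+||\alpha^-|,\qquad \phi_{\bar z}=\tfrac12\tau\cdot u_z,$$
with norms and tension taken in the flat metric. It decays at infinity, so it is the Cauchy transform of $\phi_{\bar z}$, and $\|\phi_{\bar z}\|_{L^1(\mathbb C)}\le C\delta$. Applying (5) in two charts gives
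$$\int_A|\alpha^+||\alpha^-|\le C\delta|A|^{1/2}\qquad\text{for all measurable }A\subset S^2.\tag{8}$$

Direct differentiation gives
$$d\alpha^\pm=\pm\tfrac12(u\times\tau)\,dA,\qquad\operatorname{div}\alpha^\pm=\tfrac12\tau-2e_\pm u.\tag{9}$$
In particular $u\times\tau$ has mean zero. Solve $\Delta\xi=\frac12u\times\tau$ and put $\eta=*d\xi$. Then $\operatorname{div}\eta=0$ and $\|\eta\|_{W^{1,2}}\le C\delta$. The forms $\alpha^\pm\mp\eta$ are closed, so there are maps $v_\pm:S^2\to\mathbb R^3$ with
$$dv_\pm=\alpha^\pm\mp\eta,\qquad v_++v_-=u,\qquad\int v_-=0 .$$
**From now on we write $v=v_-$.**

Up to a negligible remainder, $\eta$ is bounded pointwise:
$$|\eta|\le C\sqrt L\,\delta+\eta_*,\qquad\|\eta_*\|_6\le\delta^{10}.\tag{10}$$
To see this, start from $\|\eta\|_L\le C_1\sqrt L\,\delta$. Set $b=e^{60}C_1\sqrt L\,\delta$ and $\eta_*=|\eta|\mathbf 1_{\{|\eta|>b\}}$. Then $\int\eta_*^6\le b^{6-L}\|\eta\|_L^L\le b^6\delta^{60}\le\delta^{60}$.

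For every smooth $F:\mathbb R^3\to\mathbb R$ we have the first variation identity
$$\int e_-\Big[\operatorname{tr}_{u^\perp}D^2F(v)-2u\cdot\nabla F(v)\Big]=\int D^2F(v)(\eta,\eta)-\frac12\int\tau\cdot\nabla F(v).\tag{11}$$
To prove it, write $H=D^2F(v)$, so that $H(\alpha^-,\alpha^-)=e_-\operatorname{tr}_{u^\perp}H$. Expand $\alpha^-=dv-\eta$. The cross term $\int H(dv,\eta)=\int\langle d(\nabla F(v)),\eta\rangle$ vanishes because $\operatorname{div}\eta=0$. Also $\int H(dv,dv)=-\int\Delta v\cdot\nabla F(v)$, and $\Delta v=\frac12\tau-2e_-u$ by (9).

### 3.2. Sheets

Choose a closed round disc $D$ in the target that avoids $Y$, the sets $\omega^j(P^j)$, and the critical values of all $\omega^j$. Each component $V$ of $(\omega^j)^{-1}(D)$ is mapped diffeomorphically onto $D$. We call $U=M^j(V)$ a *sheet*, and give it the sign and scale of $\omega^j$. There are $p$ positive and $q$ negative sheets, and they are disjoint.

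Fix a smooth $f\ge0$, supported in the interior of $D$, with $\int_{S^2}f=4\pi$. By (B1) and (B3), $f(u)$ vanishes outside the sheets. By uniform convergence and the degree formula,
$$\int_Uf(u)J=\pm4\pi\qquad\text{on a sheet $U$ of sign }\pm.\tag{12}$$

**Lemma 4.** *On a sheet $U$ of sign $\pm$ and scale $\lambda$,*
$$\int_Ue_\mp\le C\delta^2,\qquad\operatorname{osc}_Uv_\mp\le C\big(\sqrt L\,\lambda\delta+\delta^{10}\big).$$

*Proof.* Write $U=M(V)$ and $\tilde u=u\circ M$, and mark the quantities belonging to $\tilde u$ with a tilde. It suffices to prove
$$\|\tilde\alpha^\mp\|_{L^6(V)}\le C\lambda\delta.$$
The first claim then follows by conformal invariance, and the second from (10) and Morrey's inequality.

Work in a conformal coordinate disc $B_2$ about a point of $V$, whose closure avoids $P^j$ and the critical points of $\omega^j$. There $\|\tilde\tau\|_2\le C\lambda\delta$, and $\nabla\tilde u$ is bounded in every $L^r$ with $r<\infty$. Hence $\|\tilde\phi_{\bar z}\|_{3/2}\le C\lambda\delta$. By (8), also $\|\tilde\phi\|_1\le C\lambda\delta$. The interior estimate for $\bar\partial$ gives $\|\tilde\phi\|_{L^6(B_1)}\le C\lambda\delta$.

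Solve $\Delta h=\tilde\tau$ on $B_2$ with zero boundary values, so that $\|h\|_{W^{2,2}}\le C\lambda\delta$. Since $\Delta(\tilde u-h)$ is bounded in $L^4$, we have $\tilde u-h\to\omega^j$ in $C^1(B_1)$.

Consequently there is $c>0$ such that $|\tilde\alpha^\pm|\ge c$ at the points of $B_1$ where $|\nabla h|\le c$. At all other points of $B_1$, $|\nabla\tilde u|\le C|\nabla h|$. In both cases
$$|\tilde\alpha^\mp|\le C(|\tilde\phi|+|\nabla h|).$$
Covering $V$ by finitely many such discs $B_1$ finishes the proof. ∎

Use $e_-=e_+-J$ on the negative sheets. Then (12) and Lemma 4 give
$$\int f(u)\,e_-=4\pi q+O(\delta^2).\tag{13}$$

### 3.3. The size of $v$

**Lemma 5.** *Put $\ell=\lambda_-+\delta^{3/2}$. Then $\|v\|_\infty\le C$, and*
$$\big|\{|v|>C\delta+t\}\big|^{1/2}\le C\ell/t\qquad\text{for all }t>0.$$

*Proof.* Since $\alpha_1^-\times\alpha_2^-=-e_-u$, equation (9) gives
$$\Delta v=*d(v\times dv)+g,\qquad|g|\le|\tau|+C|\eta|(|\nabla u|+|\eta|).$$
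Thus $\|g\|_{3/2}\le C\delta$, and Wente's estimate gives $\|v\|_\infty\le C$. Green's formula gives
$$|v(x)|\le C\delta+C_0\int\frac{|v||\nabla v|(y)}{\operatorname{dist}(x,y)}\,dy,\tag{14}$$
where $C_0$ denotes an absolute constant.

Take $K^j$ as in (B3), and let $N$ be the union of the sets $M^j(K^j)$ over negative $j$. Then $|N|\le C\lambda_-^2$ and $\int_{S^2\setminus N}|\nabla v|^2\le2\varepsilon+o(1)$. The potential in (14) maps $L^{6/5}$ to $L^3$, so
$$\|v\|_3\le C\delta+C_0\|v\|_3\|\nabla v\|_{L^2(S^2\setminus N)}+C|N|^{1/3}.$$
Fixing $\varepsilon$ small, we absorb the middle term and get $\int|v|^3\le C\ell^2$.

Apply (11) with $F(x)=(|x|^2+\delta^2)^{1/2}$, and write $R=F(v)$. We have $|\nabla F|\le1$ and $0\le D^2F\le\delta^{-1}$, and the trace of $D^2F$ on any plane is at least $1/F$. Therefore $\int e_-/R\le C$. Since $\int|\eta|^2/R\le C\delta$, also $\int|\nabla v|^2/R\le C$. It follows that
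$$\int|v||\nabla v|\le\Big(\int R^3\Big)^{1/2}\Big(\int\frac{|\nabla v|^2}R\Big)^{1/2}\le C\ell .$$
Now integrate (14) over $A=\{|v|>C\delta+t\}$ and use (5). This gives $t|A|\le C\ell|A|^{1/2}$. ∎

### 3.4. The energy error

**Proposition 6.** $\;|E(u)-4\pi(p+q)|\le C\big(\delta^2+L^{3/2}\delta\lambda_*\big).$

*Proof.* By (7), (13) and the symmetry between the signs, it suffices to prove
$$\Big|\int(1-f(u))\,e_-\Big|\le C\big(\delta^2+L^{3/2}\delta\lambda_-\big).$$

Since $1-f$ has mean zero, there is a smooth tangent field $X$ on the target with $\operatorname{div}X=1-f$. Extend $W(y)=y\times X(y)$ to a smooth compactly supported map $\mathbb R^3\to\mathbb R^3$. Then $X(y)=W(y)\times y$ on $S^2$. Our test field is
$$Z=\big(W(u)-W(v_+)\big)\times u .$$
It is orthogonal to $u$, and $|Z|\le C|v|$ because $u-v_+=v$. By (9),
$$\int\langle\alpha^-,dZ\rangle=-\frac12\int\tau\cdot Z .$$

Using $du=\alpha^++\alpha^-$ and $dv_+=\alpha^+-\eta$, we find
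$$\begin{aligned}dZ={}&DX(u)\alpha^--W(v_+)\times\alpha^-\\&+\big[(DW(u)-DW(v_+))\alpha^+\big]\times u+\big(W(u)-W(v_+)\big)\times\alpha^+\\&+\beta,\end{aligned}$$
where $\beta=(DW(v_+)\eta)\times u$. Pair each line with $\alpha^-$.

- The first line gives exactly $e_-(\operatorname{div}X)(u)=(1-f(u))\,e_-$.
- The second gives $O(|v||\alpha^+||\alpha^-|)$.
- The third integrates to $-\int v\cdot\operatorname{div}\beta-\int\langle\eta,\beta\rangle$.

Hence
$$\Big|\int(1-f(u))\,e_-\Big|\le C\delta^2+C\int Q|v|,$$
where
$$Q=|\tau|+|\alpha^+||\alpha^-|+|\nabla\eta|+|\eta|(|\nabla u|+|\eta|).$$
We have $\int Q\le C\delta$. By (8) and (10), $\int_AQ\le C\sqrt L\,\delta|A|^{1/2}+C\delta^{10}$ for every $A$. The layer-cake formula and Lemma 5 now give
$$\int Q|v|\le C\delta^2+C\sqrt L\,\delta\int_0^C\min(1,\ell/t)\,dt\le C\delta^2+CL^{3/2}\delta\ell .$$
The last step uses $\ell\ge\delta^{3/2}$. Since $L^{3/2}\delta^{5/2}\le\delta^2$, the claim follows. ∎

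### 3.5. Repulsion between opposite orientations

Assume now that $p,q\ge1$. Choose sheets $U_\pm$ of sign $\pm$ and scale $\lambda_\pm$. Let $v_0$ be a value of $v$ on $U_+$, and put $\varrho=|v-v_0|$. By Lemma 4,
$$\varrho\le C\big(\sqrt L\,\lambda_+\delta+\delta^{10}\big)\ \text{ on }U_+,\qquad|U_+|\ge c\lambda_+^2.\tag{15}$$

On $U_-$, Lemma 4 shows that $v=u+\text{const}+o(1)$. After rescaling, $u$ converges there uniformly to a diffeomorphism onto $D$. So there are a fixed $t_0\in(0,1)$ and a set $A_-\subset U_-$ with
$$\varrho\ge t_0\ \text{ on }A_-,\qquad|A_-|\ge c\lambda_-^2.\tag{16}$$

Define the continuous decreasing function
$$I(s)=\Big(\int\frac{1}{\varrho^2+s^2}\Big)^{1/2}.$$

**Lemma 7.** *Suppose $\delta^2\le s\le1$ and $I(s)\le L^{-3/2}\delta^{-1}$. Then for every $r\ge s$ and every Möbius map $M$,*
$$\big|M(\{\varrho\le r\})\big|^{1/2}\,\big|M(\{\varrho\ge t_0\})\big|^{1/2}\le Cr^{1/q},$$
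*with $C$ independent of $s$, $r$ and $M$.*

*Proof.* For $\sigma\ge s$, apply (11) with $F(x)=\frac12\log(|x-v_0|^2+\sigma^2)$. Write $R^2=\varrho^2+\sigma^2$ and $h=u\cdot(v-v_0)$. The bracket in (11) equals
$$\frac{2(\sigma^2+h^2)}{R^4}-\frac{2h}{R^2}=\frac{2\sigma^2}{R^4}+2\Big(\frac h{R^2}-\frac12\Big)^2-\frac12 .$$
The right side of (11) is at most $\|\eta/R\|_2^2+\delta I(\sigma)$. By (10) and the hypothesis,
$$\|\eta/R\|_2\le C\sqrt L\,\delta I(s)+C\delta^8\le C/L.$$
Proposition 6 gives $E_-\le4\pi q+C/L$. Therefore
$$\int\frac{2\sigma^2}{R^4}\,e_-\le2\pi q+\frac CL.$$
Conformality of $\alpha^-$ gives $|\nabla\varrho|\le\sqrt{e_-}+|\eta|$ almost everywhere. By the triangle inequality in $L^2$,
$$\int\frac{2\sigma^2}{(\varrho^2+\sigma^2)^2}|\nabla\varrho|^2\le2\pi q+\frac CL.\tag{17}$$

Put $\Lambda=\log(t_0/r)$, so that $\Lambda\le2L$. If $\Lambda\le2$ the lemma is trivial. Otherwise define
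$$\psi=\int_r^\varrho\Big(\frac1{x^2+r^2}-\frac1{x^2+t_0^2}\Big)^{1/2}dx .$$
Integrating (17) against $d\sigma/\sigma$ over $[r,t_0]$ gives
$$\int|\nabla\psi|^2\le2\pi q\Lambda+C.$$

Clearly $\psi\le0$ on $\{\varrho\le r\}$. The number $\frac{x^2}{x^2+r^2}-\frac{x^2}{x^2+t_0^2}$ lies in $[0,1]$ and is at least $1-r^2/x^2-x^2/t_0^2$. The same lower bound therefore holds for its square root. Integrating against $dx/x$ shows that $\psi\ge\Lambda-1$ on $\{\varrho\ge t_0\}$.

Let $ab$ be the product to be estimated, which we may assume is positive. Applying (6) to $\psi\circ M^{-1}$ gives
$$\log\frac{4\pi}{ab}\ge\frac{(\Lambda-1)^2}{q\Lambda+C}\ge\frac\Lambda q-C.\qquad∎$$

**Proposition 8.** *If $p,q\ge1$, then $\lambda_*\le CL^2\delta^{1/(2q-1)}$.*

*Proof.* We may assume $\lambda_+\ge\delta$. By (15), $\varrho\le s_0:=C\sqrt L\,\delta\lambda_+$ on $U_+$, and $\delta^2\le\delta\lambda_+\le s_0<1$. We claim that
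$$\lambda_-\lambda_+^{1-1/q}\le CL^2\delta^{1/q}.\tag{18}$$

Suppose first that $I(s_0)\le L^{-3/2}\delta^{-1}$. Lemma 7 with $r=s=s_0$ and $M=\mathrm{id}$, together with (15) and (16), gives $\lambda_+\lambda_-\le Cs_0^{1/q}$. This implies (18).

Otherwise, since $I(1)\le\sqrt{4\pi}$, there is $s\in(s_0,1)$ with $I(s)=L^{-3/2}\delta^{-1}$. Lemma 7 and (16) give $|\{\varrho\le r\}|\le C\lambda_-^{-2}r^{2/q}$ for $r\ge s$. Hence
$$L^{-3}\delta^{-2}=I(s)^2\le2\int_s^\infty\frac{|\{\varrho\le r\}|}{r^3}\,dr\le4\pi+\frac C{\lambda_-^2}\int_s^1r^{2/q-2}\,\frac{dr}r\le\frac{CL}{\lambda_-^2}(\delta\lambda_+)^{2/q-2}.$$
This rearranges to (18).

Finally, (18) gives $\lambda_*^{(2q-1)/q}\le CL^2\delta^{1/q}$, which implies the proposition. ∎

### 3.6. Uniform inequalities

*Proof of the inequality in Theorem 1.* By reflection, assume $m\ge0$. Note that $\delta>0$, since harmonic maps have defect zero. If no constant works, there is a sequence along which the ratio of the two sides tends to infinity. The left side is bounded, so $\delta\to0$.

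Pass to a subsequence as above. Since $\mathcal D=2E_-\to8\pi q$, we have $q=k$ and $p=k+m\ge1$. Propositions 6 and 8 give
$$|\mathcal D-8\pi k|\le CL^{7/2}\delta^{1+\frac1{2k-1}},$$
a contradiction. ∎

The same argument with $q=0$, and hence $\lambda_*=0$, recovers Topping's inequality $\mathcal D\le C\delta^2$ when $\mathcal D\le4\pi$.

For finite-time singularities we need a version with no loss at all.

**Proposition 9.** *For each $E_0$ there is $C$ with the following property. Let $u:S^2\to S^2$ be smooth with $E(u)\le E_0$. Suppose that for some $x_0$ and some $\delta\in(0,\frac12)$,*
$$\|\tau(u)\|_2\le\delta,\qquad\int\operatorname{dist}(x,x_0)^2|\nabla u|^2\le\delta^2|\log\delta| .$$
*Then $\operatorname{dist}(E(u),4\pi\mathbb Z)\le C\delta^2$.*

*Proof.* As before, it suffices to prove the bound along a subsequence of any sequence with $\delta\to0$. If $pq=0$, this is Proposition 6. So let $p,q\ge1$, and put $\sigma=L\delta$.

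The energy outside $B_\sigma(x_0)$ is at most $1/L$, which tends to zero. On each sheet the rescaled energy density converges in $L^1$ to a positive continuous function. So all but a fraction $o(1)$ of the area of each sheet lies in $B_\sigma(x_0)$.

Let $M$ be the dilation by $1/\sigma$ about $x_0$. Then
$$|M(U_+)|\ge c(\lambda_+/\sigma)^2,\qquad |M(A_-)|\ge c(\lambda_-/\sigma)^2.$$
Lemma 7 applies with $r=s=L^2\delta$, because $I(s)\le\sqrt{4\pi}/s$. With (15) and (16) it gives $\lambda_+\lambda_-\le C\sigma^2(L^2\delta)^{1/q}$. Thus $\lambda_*\le CL^2\delta^{1+1/(2q)}$, and Proposition 6 finishes the proof. ∎

## 4. Convergence at infinite time

We prove Theorem 2, apart from its last sentence, by the Łojasiewicz–Simon argument [S1]. By uniformisation, the domain metric is conformal to the round one. The energies agree and the $L^2$ norms of the tensions are comparable, so Theorem 1 applies.

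For large $t$ the flow is smooth and has constant degree. Put $\delta(t)=\|\partial_tu\|_2$. Then $E'=-\delta^2$, so $\delta(t_i)\to0$ along some sequence $t_i\to\infty$. By bubbling and monotonicity, $y(t)=\mathcal D(u(t))-8\pi k$ decreases to $0$ for some integer $k\ge0$. If $y$ reaches zero the flow becomes stationary, so assume $y>0$.

For large $t$ we have $y\le C\delta^a$. Here $a=2$ if $k=0$, and $a$ is any number in $(1,\frac{2k}{2k-1})$ if $k\ge1$. Hence
$$y'\le-cy^{2/a},\qquad-(y^{1-1/a})'\ge c\delta,\qquad\int_t^\infty\delta\le Cy(t)^{1-1/a}.$$
So $u(t)$ converges in $L^2$ to a map $u_\infty$, and $\|u(t)-u_\infty\|_2\le Cy(t)^{1-1/a}$. The rates follow.

- If $k=0$, then $y$ decays exponentially.
- If $k\ge2$, then $y^{1-1/a}\le Ct^{-(a-1)/(2-a)}$. The number $\frac{a-1}{2-a}$ tends to $\frac1{2k-2}$ as $a\uparrow\frac{2k}{2k-1}$.
- If $k=1$, Theorem 1 gives $\delta^2\ge cy|\log y|^{-4}$. Thus $(|\log y|^5)'\ge c$ and $y\le Ce^{-ct^{1/5}}$.

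For $\varphi\in C^1(S^2)$,
$$\Big|\frac d{dt}\int\varphi\,e(u)\Big|\le C\|\varphi\|_{C^1}(\delta^2+\delta).$$
The right side is integrable in time, so the energy measures converge. Bubbling along $t_i$ shows that $u_\infty$ is harmonic and that the limit measure has the stated form. Every point other than the $x_j$ has a neighbourhood with small energy for all large $t$. The parabolic small energy estimate gives smooth convergence there. ∎

## 5. Sharpness

Write the round metric as $\cosh^{-2}\!s\,(ds^2+d\varphi^2)$, and consider
$$u=(\sin\theta\cos k\varphi,\ \sin\theta\sin k\varphi,\ \cos\theta),\qquad\theta=\theta(s).\tag{19}$$
For such maps,
$$E=\pi\int(\theta_s^2+k^2\sin^2\theta)\,ds,\qquad\|\tau\|_2^2=2\pi\int(\theta_{ss}-k^2\sin\theta\cos\theta)^2\cosh^2\!s\,ds .$$

Let $\epsilon>0$ be small. Let $\chi$ be smooth and even, with $0\le\chi\le1$, $\chi=1$ on $[-\epsilon,\epsilon]$, and support in $[-2,2]$. Define $\theta^\epsilon$ by
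$$\theta_s=k\sqrt{\sin^2\theta+\epsilon^2\chi(\theta)},\qquad\theta(0)=0 .$$
It is odd and increases from $-\pi$ to $\pi$. The resulting map $u^\epsilon$ is holomorphic near one pole and antiholomorphic near the other. It is smooth and has degree zero. We have
$$\theta_{ss}-k^2\sin\theta\cos\theta=\tfrac12k^2\epsilon^2\chi'(\theta),\qquad s=\tfrac1k\log\tfrac\theta\epsilon+O(1)\quad\text{for }\epsilon\le\theta\le2.\tag{20}$$
Changing variables from $s$ to $\theta$ gives
$$E-8\pi k=\pi\int(\theta_s-k|\sin\theta|)^2ds\asymp\int\frac{\epsilon^4\chi^2\,d\theta}{(\theta^2+\epsilon^2)^{3/2}}\asymp\epsilon^2$$
and
$$\delta^2=\|\tau\|_2^2\asymp\epsilon^{4-2/k}\int_\epsilon^2\chi'(\theta)^2\,\theta^{2/k-1}d\theta .$$

**The exponent.** Fix $\chi$ with $\chi=1$ on $[-1,1]$. Then $\delta\asymp\epsilon^{2-1/k}$, so $\mathcal D-8\pi k\asymp\delta^{2k/(2k-1)}$.

**The logarithm.** For $k=1$ take $\chi(\theta)=\chi_0(\log|\theta|/\log\epsilon)$, where $\chi_0=0$ on $(-\infty,0]$ and $\chi_0=1$ on $[1,\infty)$. Then $\delta^2\asymp\epsilon^2/|\log\epsilon|$, so $\mathcal D-8\pi\asymp\delta^2|\log\delta|$.

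**Other degrees.** On some coordinate disc, $u^\epsilon$ is given stereographically by a bounded holomorphic function $F(z)$. For $m>0$, replace it by $F(z)+b\,\zeta(z)z^{-m}$, where $\zeta$ is a cutoff equal to $1$ near $0$. The new map has degree $m$. As $b\to0$, its values of $\mathcal D=2E_-$ and $\|\tau\|_2$ tend to those of $u^\epsilon$. Reflection handles $m<0$. This completes the proof of Theorem 1.

**The rate in Theorem 2.** We use a barrier argument of the kind introduced in [CDY]. Let $k\ge2$ and fix $\chi$ with $\chi=1$ on $[-1,1]$. For maps (19) the flow is
$$\theta_t=\cosh^2\!s\,(\theta_{ss}-k^2\sin\theta\cos\theta).$$
Differentiate the relation $s=\frac1k\int_0^{\theta^\epsilon}(\sin^2x+\epsilon^2\chi(x))^{-1/2}dx$ in $\epsilon$. This shows that $\partial_\epsilon\theta^\epsilon\ge0$ for $s\ge0$, and that $\partial_\epsilon\theta^\epsilon\ge c/\epsilon$ where $1\le\theta^\epsilon\le2$.

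By (20), $\theta^{\epsilon(t)}$ is therefore a subsolution on $s\ge0$ if $\epsilon'=-A\epsilon^{3-2/k}$ with $A$ large. For this choice, $\epsilon(t)^{1/k}\asymp t^{-1/(2k-2)}$ for large $t$.

Start the flow at $u^{\epsilon(0)}$ with $\epsilon(0)$ small. While smooth, it keeps the form (19), with $\theta$ odd in $s$ and $\theta\to\pi$ as $s\to\infty$. The maximum principle gives
$$\theta^{\epsilon(t)}\le\theta\le\pi\qquad\text{for }s\ge0.$$
It applies because the zeroth order coefficient in the equation for each difference is negative for large $s$, and hence bounded above.

By symmetry, singularities can only occur at the poles. On bounded time intervals, the barriers keep the image of a neighbourhood of each pole inside a small cap, which contains no nonconstant harmonic sphere. So the flow is smooth for all time.

We have $8\pi k\le E(u(t))\le8\pi k+C\epsilon(0)^2$, so $\mathcal D(u(t))\to8\pi k$. The limit $u_\infty$ equals $(0,0,1)$ on the equator and is therefore constant. Finally, $1\le\theta\le\pi$ on a set of area at least $c\,\epsilon(t)^{2/k}$. Hence $\|u(t)-u_\infty\|_2\ge ct^{-1/(2k-2)}$. This completes the proof of Theorem 2.

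## 6. Finite-time singularities

### 6.1. A Gaussian inequality with the sharp constant

Waldron's weighted inequality [W2] has exponent $2-\beta$ for any $\beta>0$. Proposition 9 yields exponent $2$, with asymptotic constant $1$. Put $G=e^{-|y|^2/4}$ and $\|g\|_G^2=\int|g|^2G\,dy$.

**Lemma 10.** *Let $u_i:B_{R_i}\subset\mathbb R^2\to S^2$ be smooth with bounded energy, where $R_i\to\infty$. Suppose that $0<\delta_i\to0$ and*
$$\|\tau(u_i)-\tfrac12y\cdot\nabla u_i\|_G\le\delta_i,\qquad\big\||y|\nabla u_i\big\|_G\le C\delta_i,\qquad\Phi_i:=\int e(u_i)G\to\Phi_0 .$$
*Then $\limsup\,(\Phi_i-\Phi_0)/\delta_i^2\le1$.*

*Proof.* Pass to a subsequence realising the limit superior. Note that $\|\tau(u_i)\|_G\le C\delta_i$.

*Outer region.* Rotate the target so that $u_i(1,0)$ is a fixed point $\nu$. By (4), $w_i=(u_i-\nu)/\delta_i$ is bounded in $W^{2,2}_{\rm loc}(\mathbb R^2\setminus0)$. A subsequence converges weakly to a map $w$. Since $\nu\cdot w_i=-\frac12\delta_i|w_i|^2$ and $\Delta w_i=\tau(u_i)/\delta_i-\delta_i|\nabla w_i|^2u_i$, on $\mathbb R^2\setminus0$ we have
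$$w\perp\nu,\qquad\|\Delta w\|_G+\big\||y|\nabla w\big\|_G<\infty,\qquad\|\Delta w-\tfrac12y\cdot\nabla w\|_G\le1 .$$

Near $0$, $w$ is the sum of a $W^{2,2}$ function and a harmonic function on the punctured disc. The condition $|y|\nabla w\in L^2$ excludes all singular terms except $b\log|y|$, where $b\perp\nu$.

To see that $b=0$, let $\zeta_r$ be a standard radial cutoff at scale $r$. Since $\operatorname{div}(u_i\times\nabla u_i)=u_i\times\tau(u_i)$,
$$\Big|\int u_i\times(\nabla\zeta_r\cdot\nabla u_i)\Big|\le Cr\delta_i.$$
Divide by $\delta_i$, let $i\to\infty$, and then let $r\to0$. This gives $\nu\times b=0$, so $b=0$.

Thus $w\in W^{2,2}_{\rm loc}(\mathbb R^2)$ and $\|\nabla w\|_G<\infty$. Let $\bar w$ be the Gaussian mean of $w$. Integration by parts and the Gaussian Poincaré inequality $\|w-\bar w\|_G^2\le2\|\nabla w\|_G^2$ give
$$\|\nabla w\|_G^2=-\int(w-\bar w)\cdot(\Delta w-\tfrac12y\cdot\nabla w)\,G\le\sqrt2\,\|\nabla w\|_G .$$
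So $\frac12\|\nabla w\|_G^2\le1$.

The gradients $\nabla w_i$ converge in $L^2$ on compact subsets of $\mathbb R^2\setminus0$. The bound on $\||y|\nabla w_i\|_G$ controls the tails at infinity. Hence, for every $r>0$,
$$\limsup\ \delta_i^{-2}\int_{|y|>r}e(u_i)G\le1.\tag{21}$$

*Inner region.* Given $\kappa\in(0,1)$, choose $r\le\kappa$ with $\|\nabla w\|_{L^2(B_{4r})}\le\kappa$. The constants below do not depend on $\kappa$ or $r$. Put $c_i=u_i(r,0)$. By (4), for large $i$,
$$\|u_i(r\,\cdot)-c_i\|_{W^{2,2}(B_2\setminus B_1)}\le C\kappa\delta_i.$$

Let $\zeta$ be a cutoff equal to $1$ on $B_1$ and supported in $B_2$. Let $\tilde u_i(z)$ be the radial projection to $S^2$ of $c_i+\zeta(z)(u_i(rz)-c_i)$. Viewed as a map on the round sphere $\mathbb C\cup\{\infty\}$, it satisfies
$$\|\tau(\tilde u_i)\|_2\le C\kappa\delta_i=:\tilde\delta_i,\qquad\int\operatorname{dist}(z,0)^2|\nabla\tilde u_i|^2\le Cr^{-2}\delta_i^2 .$$
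For large $i$ the last quantity is at most $\tilde\delta_i^2|\log\tilde\delta_i|$. Proposition 9 therefore gives
$$\operatorname{dist}(E(\tilde u_i),4\pi\mathbb Z)\le C\kappa^2\delta_i^2.$$

Since $0\le1-G\le|y|^2/4$, the hypotheses imply $E(\tilde u_i)-\Phi_i\to0$. So for large $i$ the multiple of $4\pi$ nearest to $E(\tilde u_i)$ is $\Phi_0$, and
$$\int_{B_r}e(u_i)G\le E(\tilde u_i)\le\Phi_0+C\kappa^2\delta_i^2 .$$
Add (21) and let $\kappa\to0$. ∎

### 6.2. Proof of Theorem 3

Choose $\varepsilon>0$ with $\gamma=\frac{1-4\varepsilon}{1+\varepsilon}$. Take isothermal coordinates centred at $x_0$ and rescale parabolically. We may then assume that $u$ is defined on $\overline{B_1}\subset\mathbb R^2$ and solves
$$\partial_tu=a(x)\tau,\qquad|a-1|\le\varepsilon,$$
where $\tau$ is the Euclidean tension. All integrals below are over $B_1$. Boundary terms are exponentially small because $u$ is smooth near $\partial B_1$ up to time $T$.

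**Step 1: monotonicity.** Put $s=T-t$ and $\Gamma=e^{-|x|^2/4s}$. Let $\|\cdot\|$ be the norm of $L^2(\Gamma\,dx)$, and define
$$\Phi(s)=\int e(u)\Gamma,\qquad P=\frac1{4s^2}\int|x|^2e(u)\Gamma,\qquad V=\frac{x\cdot\nabla u}{2s},\qquad\hat\tau=\tau-V .$$
As in [W2, Lemma 2.1], test the identity $\operatorname{div}(\nabla u\otimes\nabla u-e(u)\,\mathrm{Id})=\tau\cdot\nabla u$ with $x\Gamma$. This gives
$$P=-\int\hat\tau\cdot V\,\Gamma+O(s^{10}).$$
Since $\|V\|^2\le2P$, it follows that
$$P\le2\|\hat\tau\|^2+O(s^{10}),\qquad\|\tau\|\le3\|\hat\tau\|+O(s^5).\tag{22}$$
Therefore
$$\begin{aligned}\Phi'(s)&=\int\partial_tu\cdot\hat\tau\,\Gamma+P+O(s^{10})\\&=\int(a\tau-V)\cdot\hat\tau\,\Gamma+O(s^{10})\ \ge\ (1-4\varepsilon)\|\hat\tau\|^2-Cs^{10}.\end{aligned}$$
With $\delta(s)^2=s\|\hat\tau\|^2+s^2$, we obtain
$$s\Phi'(s)\ge(1-4\varepsilon)\delta(s)^2-Cs^2.\tag{23}$$
In particular $\Phi_0=\lim_{s\downarrow0}\Phi(s)$ exists, and $\Phi(s)\ge\Phi_0-Cs^2$.

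**Step 2: decay.** We claim that $\Phi(s)-\Phi_0\le(1+\varepsilon)\delta(s)^2$ for all small $s$. If this failed along a sequence $s_i\to0$, then $\delta(s_i)\to0$. By (22), the maps $u(\sqrt{s_i}\,y,T-s_i)$ would satisfy the hypotheses of Lemma 10 and contradict its conclusion.

Now (23) gives $s\Phi'\ge\gamma(\Phi-\Phi_0)-Cs^2$, that is,
$$\big(s^{-\gamma}(\Phi-\Phi_0)\big)'\ge-Cs^{1-\gamma}.$$
Integrating from $s$ to a fixed small value yields
$$-Cs^2\le\Phi(s)-\Phi_0\le Cs^\gamma.\tag{24}$$

**Step 3: proof of (2).** Fix a small $R$. For $0<s\le R^2$ put $b=R^2+3s$ and $\varphi=e^{-|x|^2/b}$. Young's inequality gives
$$\begin{aligned}\frac d{dt}\int e(u)\varphi&\le\int e(u)\Big(\partial_t\varphi+\frac{a|\nabla\varphi|^2}{2\varphi}\Big)+O(R^{10})\\&=\int e(u)\varphi\,\frac{|x|^2}{b^2}(2a-3)+O(R^{10})\ \le\ CR^{10}.\end{aligned}$$
At $s=R^2$ we have $\varphi=\Gamma$. Hence, for $s\le R^2$,
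$$\int e(u(t))\,e^{-|x|^2/R^2}\le\Phi(R^2)+CR^{10}.$$
If $s\le R^2/8$, then $\Gamma\le e^{-2|x|^2/R^2}$. Subtracting $\Phi(s)$ and using (24), we get
$$\int e(u(t))\Big(e^{-|x|^2/R^2}-e^{-2|x|^2/R^2}\Big)\le\Phi(R^2)-\Phi(s)+CR^{10}\le CR^{2\gamma}.$$
The weight on the left is nonnegative, and it is at least $c|x|^2/R^2$ on $B_R$. This proves (2) for $R^2\ge8s$. Smaller radii follow from the case $R^2=8s$.

**Step 4: consequences.** By (2), the energy on $B_{|x|/2}(x)$ is at most $C|x|^{2\gamma}$ throughout $[T-|x|^2/4,T]$. The parabolic small energy estimate gives $|\nabla u(x,T)|\le C|x|^{\gamma-1}$. Hence $u(T)$ extends to a $C^\gamma$ map across $x_0$.

Also by (2), the energy on $B_{\sqrt s}\setminus B_{s^\gamma}$ is at most $Cs^{1-\gamma}$. The energy on a dyadic annulus of radius $r\ge\sqrt s$ is at most $Cr^{2\gamma}$. Summing over these annuli gives (3). ∎
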